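\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dens}{\operatorname{dens}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Approximation with the optimal Lipschitz constant]{Smooth approximation of Lipschitz functions on Banach-Finsler manifolds with the optimal constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Lipschitz function $f$ on a Riemannian manifold of any density can be finely approximated by $C^\infty$-smooth functions $g$ with $\Lip(g)\le\Lip(f)+r$, for each $r>0$. More generally, let $M$ be a $K$-weak-uniform Finsler manifold modeled on a weakly compactly generated space with a Lipschitz $C^k$-smooth bump. Then $C^k$-smooth approximation is possible with $\Lip(g)\le K^2\Lip(f)+r$. The bump is necessary, and the factor $K^2$ is optimal for every $K$. For $k=1$ the result also covers Asplund spaces which have a norming Markushevich basis or embed uniformly into some $c_0(\Gamma)$. As a step towards arbitrary Asplund spaces, we prove that all of them admit a Lipschitz $C^1$-smooth bump and $C^1$-smooth partitions of unity.
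\end{abstract}

\maketitle

\section{Introduction}

Can a Lipschitz function on a non-separable Riemannian manifold always be uniformly approximated by Lipschitz functions of class $C^\infty$? For separable manifolds this was proved by Azagra, Ferrera, L\'opez-Mesas and Rangel \cite{AFLR}. Jim\'enez-Sevilla and S\'anchez-Gonz\'alez \cite{JS} took up the general question and obtained approximations of class $C^1$. We answer it affirmatively, as a consequence of a sharp form of their theorem on Finsler manifolds.

A Banach space $X$ has \emph{property $(*^k)$ with constant $C_0$} if every $1$-Lipschitz function on $X$ is a uniform limit of $C_0$-Lipschitz, $C^k$-smooth functions. The main result of \cite{JS}, Theorem 3.4, assumes this with the same $C_0$ for all equivalent norms. On a $K$-weak-uniform Finsler manifold modeled on $X$, it gives approximations with $\Lip(g)\le 2C_0K^2\Lip(f)$. For separable $X$ the value given there is $C_0\le602$.

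Property $(*^k)$ is known for separable spaces with a Lipschitz $C^k$-smooth bump, by work begun by Fry \cite{F1} and completed by H\'ajek and Johanis \cite{HJ}. It is also known for spaces with a bi-Lipschitz embedding into $c_0(\Gamma)$ whose coordinates are $C^k$-smooth \cite{HJc0,HJ}. Whether $C_0$ can then be chosen independently of the norm is left open in \cite[Remark 3.2]{JS}. Hilbert spaces of density at least $\aleph_\omega$ have no such embedding (see \cite{HJS}). Property $(*^1)$ holds in Hilbert spaces \cite{LL} and in super-reflexive spaces \cite{Jo}; a recent list of the known cases is in \cite{JZ}. Lipschitz smooth approximation on weakly compactly generated (WCG) spaces was announced in \cite{F2}, but its author later reported a gap. The preprint \cite{FK} proposes a repair for spaces with a $C^k$-smooth norm, with an unspecified constant. That case is not listed in \cite{JZ}, and we do not use it.\footnote{By Lemma 1 and Remark 1 of \cite{FK}, the continuous function $x\mapsto\|Sx\|_\infty$ defined there, which is close to $f$, would take only finitely many values. So that argument also appears to be incomplete.}

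Section 2 contains the definitions and two ways of assembling a function from pieces. In Section 3 we prove the main result, Theorem \ref{main}, which gives
\[
\Lip(g)\le K^2\Lip(f)+r
\]
whenever $X$ is WCG and has a Lipschitz $C^k$-smooth bump. The key point is that, under a combinatorial condition (FN), property $(*^k)$ with some constant implies $(*^k)$ with every constant greater than $1$, for every equivalent norm. All the spaces with $(*^k)$ mentioned above satisfy (FN), so this also settles the question from \cite[Remark 3.2]{JS}.

Section 4 gives the consequences for Riemannian manifolds and for uniform bumpability. In Section 5 we show that $K^2$ cannot be lowered.

We have not been able to remove (FN). Without it we only replace $2C_0K^2$ by any constant greater than $C_0K^2$, and we do not know whether every Asplund space has $(*^1)$. In Section 6 we prove that every Asplund space has the corresponding property for seminorms on bounded sets. This yields $C^1$-smooth bumps and partitions of unity.

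Throughout, spaces are real, $k\in\mathbb N\cup\{\infty\}$, $B(x,r)$ is an open ball and $B_{X^*}$ is the closed dual unit ball. A bump is a non-zero function with bounded support. For other terms see \cite{DGZ,HMVZ}.

\section{Preliminaries and Tools}

By a \emph{$C^k$ Finsler manifold} we mean a connected paracompact $C^k$ manifold $M$, modeled on a Banach space $X$, with a continuous function on $TM$ whose restriction $\|\cdot\|_x$ to each $T_xM$ is a compatible norm. We always assume the following condition from \cite{JS}, for some $K\ge1$.

\begin{defn}
$M$ is \textbf{$K$-weak-uniform} if each $p\in M$ lies in the domain $U$ of a chart $\varphi$ such that, with $|||v|||=\|d\varphi^{-1}(\varphi(p))v\|_p$,
\begin{equation}\label{wu}
K^{-1}|||v|||\le\|d\varphi^{-1}(\varphi(x))v\|_x\le K|||v|||\qquad(x\in U,\ v\in X).
\end{equation}
\end{defn}

Finsler manifolds in the sense of Palais, and in particular Riemannian manifolds, are $K$-weak-uniform for every $K>1$. Lipschitz constants refer to the distance $d_M$ given by the lengths of piecewise $C^1$ paths, which induces the topology of $M$. For $g\in C^1(M)$,
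\begin{equation}\label{mv}
\Lip(g)=\sup_{x\in M}\|dg(x)\|_x .
\end{equation}
One inequality follows by integration. The other holds because $d_M(\gamma(0),\gamma(t))\le t\|\gamma'(0)\|_{\gamma(0)}+o(t)$ for every $C^1$ path $\gamma$.

We shall use the following known results.
\begin{enumerate}
\item[(A)] $X$ is Asplund if and only if every non-empty bounded subset of $X^*$ has non-empty relatively weak$^*$ open subsets of arbitrarily small diameter. A space with a $C^1$-smooth bump is Asplund \cite[Sections I.5 and II.5]{DGZ}.
\item[(B)] A WCG Asplund space has a shrinking Markushevich basis, that is, a biorthogonal system $(e_\gamma,e_\gamma^*)$ with $\spn\{e_\gamma\}$ dense in $X$ and $\spn\{e_\gamma^*\}$ dense in $X^*$ \cite[Chapter 6]{HMVZ}.
\item[(C)] A non-separable WCG space has projections $(P_\alpha)_{0\le\alpha\le\mu}$ of norm at most $1$ such that $P_0=0$, $P_\mu=I$, $\dens P_\alpha X<\dens X$ for $\alpha<\mu$, and $\alpha\mapsto P_\alpha x$ is continuous for each $x$ (Amir and Lindenstrauss; see \cite[Chapter VI]{DGZ}).
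\item[(D)] A separable space with a Lipschitz $C^k$-smooth bump has $(*^k)$ \cite{HJ}.
\item[(E)] If $X$ embeds uniformly into some $c_0(\Gamma)$, it has a point-finite cover by sets of uniformly bounded diameter such that each ball $B(x,1)$ lies in a member of the cover (Pelant; see \cite{HJS}).
\item[(F)] Let $\{U_\gamma\}$ be an open cover of a metric space $M$. There are open covers $\{V_{n,\gamma}\}$ and $\{W_{n,\gamma}\}$, $n\ge1$, the second locally finite, with $V_{n,\gamma}\subset W_{n,\gamma}\subset U_\gamma$, such that $\dist(V_{n,\gamma},M\setminus W_{n,\gamma})$ and $\dist(W_{n,\gamma},W_{n,\gamma'})$, $\gamma\ne\gamma'$, are at least $2^{-n-1}$ (M.~E.~Rudin; see \cite[Lemma 3.3]{JS}).
\end{enumerate}

For a bounded set $L\subset X^*$ put $p_L(x)=\sup_{\xi\in L}\xi(x)$. If $p$ is continuous and sublinear, we call $h$ \emph{$p$-Lipschitz} when $h(x)-h(y)\le p(x-y)$ for all $x,y$ in its domain. This condition is preserved by convex combinations and by finite-valued suprema and infima, and it is local on open convex sets. The formula $\inf_y\{h(y)+p(x-y)\}$ extends such a function to a $p$-Lipschitz function on $X$.

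For a locally Lipschitz function $h$ on an open subset of $X$, let
\[
\osc(h,x)=\inf\{\Lip((h-\xi)|_{B(x,r)}):\ \xi\in X^*,\ r>0\}.
\]
This is a seminorm in $h$, and it vanishes exactly when $h$ is strictly differentiable at $x$. Thus $h$ is $C^1$-smooth if and only if $\osc(h,\cdot)\equiv0$. If $\Psi$ is $C^1$-smooth, linearizing it at $(h_1(x),\dots,h_m(x))$ gives
\begin{equation}\label{chain}
\osc(\Psi(h_1,\dots,h_m),x)\le\sum_j|\partial_j\Psi|\,\osc(h_j,x).
\end{equation}

The next two lemmas put the patching method of \cite{AFLR,HJ,JS} in the form we need.

\begin{lem}\label{pu}
For every open cover $\{U_\gamma\}$ of a metric space $M$ there is a locally finite partition of unity $\{\psi_{n,\gamma}\}$ by Lipschitz functions, with $\supp\psi_{n,\gamma}\subset U_\gamma$, whose supports are pairwise disjoint for each fixed $n\ge1$.

Suppose that $M$ is a $C^k$ Finsler manifold and that, for some constant $A$, every $1$-Lipschitz function on $M$ is on each $U_\gamma$ a uniform limit of $C^k$-smooth functions with derivatives bounded by $A$. Then the $\psi_{n,\gamma}$ can be taken $C^k$-smooth.
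\end{lem}

\begin{proof}
Apply (F), discarding the indices with $V_{n,\gamma}$ empty. Let $u_{n,\gamma}$ be $\dist(\cdot,V_{n,\gamma})$ or, in the second case, a smooth approximation of it on $U_\gamma$ within $2^{-n-4}$. Take a smooth $\theta_n:\Real\to[0,1]$ equal to $1$ up to $2^{-n-4}$ and to $0$ from $2^{-n-3}$ on. Then $h_{n,\gamma}=\theta_n\circ u_{n,\gamma}$, extended by zero, equals $1$ on $V_{n,\gamma}$ and has support in $W_{n,\gamma}$. Its Lipschitz constant is bounded in terms of $n$, so $h_n=\sum_\gamma h_{n,\gamma}=\sup_\gamma h_{n,\gamma}$ is Lipschitz. Put $\psi_{n,\gamma}=h_{n,\gamma}\prod_{j<n}(1-h_j)$.
\end{proof}

For such a partition, an index $i=(n,\gamma)$ and $\tau>0$, write $U_i=U_\gamma$ and
\begin{equation}\label{tau}
\tau_i=2^{-n}\tau/(1+\Lip(\psi_i)).
\end{equation}
For each $x$, the sum of $\tau_i\Lip(\psi_i)$ over the indices with $x\in\supp\psi_i$ is at most $\tau$.

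\begin{lem}\label{glue}
Let $M=X$. Let $f:X\to\Real$ and $g_i:U_i\to\Real$ be locally $A$-Lipschitz, with $|g_i-f|\le\tau_i$ on $U_i$, and put $g=\sum_i\psi_ig_i$. Then $|g-f|\le\tau$, and for each $x_0$ the function $g-\sum_i\psi_i(x_0)g_i$ is $2\tau$-Lipschitz on a ball around $x_0$. This ball does not depend on $f$ or on the $g_i$.
\end{lem}

\begin{proof}
The first claim is clear. Let $I=\{i:x_0\in\supp\psi_i\}$. On a small ball $B$ around $x_0$, the function in question equals $\sum_{i\in I}(\psi_i-\psi_i(x_0))(g_i-f)$. Its Lipschitz constant on $B$ is at most $\tau+2A\sum_{i\in I}\sup_B|\psi_i-\psi_i(x_0)|$.
\end{proof}

The second tool is a smooth supremum. The lemma, and the device of meeting its hypotheses by adding a small bonus at the jumps of a transfinite sequence, are variants of the method of Talagrand and Haydon \cite{Hay}. That method was applied to WCG spaces in \cite{F2,FK}. Fix a $C^\infty$-smooth function $\phi$ on $\Real$ with $\phi=0$ on $(-\infty,0]$, $\phi'>0$ on $(0,\infty)$ and $\phi(1)=1$.

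\begin{lem}\label{sup}
Let $\Phi$ and $t_i$, $i\in I$, be continuous functions on an open set $U\subset X$, and let $a,a_i>0$. Assume that
\begin{enumerate}
\item[(i)] $t_i\le\Phi+a$ for all $i$;
\item[(ii)] for each $x$ there is $i$ with $t_i(x)>\Phi(x)+a_i$;
\item[(iii)] for each $\varepsilon>0$ the sets $\{t_i>\Phi+\varepsilon\}$ form a locally finite family.
\end{enumerate}
Then $\sum_i\phi((t_i(x)-s)/a_i)=1$ has a unique solution $s=g(x)$, and $\Phi<g<\Phi+a$. Locally $g=\Psi(t_{i_1},\dots,t_{i_m})$, where $\Psi$ is $C^\infty$-smooth, $\partial_j\Psi\ge0$ and $\sum_j\partial_j\Psi=1$. If $\tilde g$ comes from another such family $(\tilde t_i)$ with the same $a_i$, then $|g-\tilde g|\le\sup_i|t_i-\tilde t_i|$.
\end{lem}

\begin{proof}
The sum is non-increasing in $s$. By (iii) it is locally finite on $\{(x,s):s>\Phi(x)\}$, and there its derivative in $s$ is negative wherever the sum is positive. By (ii) it exceeds $1$ for $s$ slightly above $\Phi(x)$, and by (i) it vanishes at $s=\Phi(x)+a$. This gives $g$. The implicit function theorem, applied to the finitely many terms present near $(x,g(x))$, gives $\Psi$ and the assertions on its derivatives. The last claim follows from the monotonicity of $\phi$.
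\end{proof}

By the mean value theorem, $g$ is locally $p$-Lipschitz if all the $t_i$ are $p$-Lipschitz.

\section{Smooth Approximation of Functions}

We first introduce the condition on the model space. Its name reflects an analogy with the Freese-Nation property of lattices \cite{FN}.

\begin{defn}
A Banach space $X$ has \textbf{property (FN)} if there is $c\ge1$ such that the following holds for each $\delta>0$. There are a set $D\subset X$ with $X=\bigcup_{b\in D}B(b,\delta)$ and finite-dimensional subspaces $F_b\ni b$, $b\in D$, such that for all $a,b\in D$ some $w\in F_a\cap F_b$ satisfies
\[
\|a-w\|+\|w-b\|\le c\|a-b\|.
\]
\end{defn}

This property is invariant under renorming.

\begin{lem}\label{fn}
$X$ has (FN) if it has a norming Markushevich basis, in particular if it is WCG and Asplund. It also has (FN) if it embeds uniformly into some $c_0(\Gamma)$.
\end{lem}

\begin{proof}
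Let $(e_\gamma,e_\gamma^*)$ be a norming basis and $D=\spn\{e_\gamma\}$. By compactness of finite-dimensional spheres, there is $\lambda$ such that every finite set $G$ of indices lies in a finite set $G^+$ with
\[
\|y\|\le\lambda\sup\{\xi(y):\xi\in B_{X^*}\cap\spn\{e^*_\gamma\}_{\gamma\in G^+}\}\qquad(y\in\spn\{e_\gamma\}_{\gamma\in G}).
\]
If the support $G_0$ of $b\in D$ has $m$ elements, put $G_{j+1}=G_j^+$ and $F_b=\spn\{e_\gamma\}_{\gamma\in G_m}$. Given $a\in D$, we may assume by symmetry that its support has at most $m$ elements. It then misses $G_{j+1}\setminus G_j$ for some $0\le j\le m$. Let $w=\sum_{\gamma\in G_j}e_\gamma^*(a)e_\gamma\in F_a\cap F_b$. The vector $w-b$ is supported in $G_j$ and agrees with $a-b$ on $G_{j+1}$. Hence $\|w-b\|\le\lambda\|a-b\|$, and $c=2\lambda+1$ works. The WCG case follows from (B).

Now let $\mathcal U$ be a cover as in (E), with diameters at most $R$, and let $D$ be a maximal $\delta$-separated set. Mark a point in each member of each dilated cover $2^j\delta\,\mathcal U$, $j\ge1$. Let $F_b$ be spanned by $b$ and the marked points of the members of $2^j\delta\,\mathcal U$ containing $b$, for all $j$ with $2^{j-1}\delta\le\|b\|$. Take $a\ne b$ in $D$. If $\|a-b\|>\min\{\|a\|,\|b\|\}$, then $w=0$ works with $c=3$. Otherwise choose $j$ with $2^{j-1}\delta\le\|a-b\|<2^j\delta$. Some member of $2^j\delta\,\mathcal U$ contains $a$ and $b$, and its marked point works with $c=4R$.
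\end{proof}

\begin{thm}\label{main}
Let $X$ be a Banach space satisfying one of the following conditions:
\begin{enumerate}
\item[(a)] $X$ has (FN), and it has $(*^k)$ for some equivalent norm and some constant;
\item[(b)] $X$ is Asplund and has (FN), and $k=1$;
\item[(c)] $X$ is WCG and has a Lipschitz $C^k$-smooth bump.
\end{enumerate}
Then $X$ has $(*^k)$ with every constant greater than $1$, for every equivalent norm. Moreover, let $M$ be a $K$-weak-uniform $C^k$ Finsler manifold modeled on $X$. For every Lipschitz $f:M\to\Real$, every continuous $\varepsilon:M\to(0,\infty)$ and every $r>0$ there is $g\in C^k(M)$ with
\[
|g(p)-f(p)|<\varepsilon(p)\quad(p\in M),\qquad \Lip(g)\le K^2\Lip(f)+r.
\]
\end{thm}

The main step is to approximate all the functionals in $B_{X^*}$ at once, using locally only finitely many of them up to a small error. Call a family of functions on an open set \emph{$\eta$-tame} if each point has a neighborhood on which all members of the family are $(p_E+\eta\|\cdot\|)$-Lipschitz, for a single finite set $E\subset B_{X^*}$.

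\begin{prop}\label{tame}
Let $X$ be an Asplund space with (FN), and let $\eta,\delta>0$. There is an $\eta$-tame family $(s_\xi)_{\xi\in B_{X^*}}$ on $X$ such that $|s_\xi(x)-\xi(x)|\le\delta$ for all $\xi$ and $x$.
\end{prop}

\begin{proof}
Give $B_{X^*}$ the weak$^*$ topology. Fix $\varepsilon>0$ with $\eta_0:=2c\varepsilon\le1$. Call $L\subset B_{X^*}$ \emph{good} if for all $\eta>\eta_0$ and $\delta>0$ there is an $\eta$-tame family $(s_\xi)_{\xi\in L}$ on $X$ with $|s_\xi-\xi|\le\delta$. As $\varepsilon$ is arbitrarily small, it suffices to show that $B_{X^*}$ is good.

Subsets and finite unions of good sets are good. Let $Z$ be the set of points of $B_{X^*}$ which have no good neighborhood. Then every compact set disjoint from $Z$ is good. Suppose that $Z\ne\emptyset$. By (A) there are $\xi_0\in Z$ and a compact neighborhood $L$ of $\xi_0$ in $B_{X^*}$ such that $L\cap Z$ has diameter at most $\varepsilon$. We reach a contradiction by proving that $L$ is good.

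Fix $\eta>\eta'>\eta_0$ and $\delta>0$. Take $D$ and $(F_b)$ from (FN) for $\delta/6$. For $\xi\in L$ let
\[
D_\xi=\{b\in D:\ \|(\xi-\xi_0)|_{F_b}\|<2\varepsilon\}.
\]
If $a,b\in D_\xi$ and $w$ is given by (FN), then $a-w\in F_a$ and $w-b\in F_b$, so
\[
|(\xi-\xi_0)(a-b)|\le2\varepsilon(\|a-w\|+\|w-b\|)\le\eta_0\|a-b\|.
\]
Hence there is $t_\xi:X\to\Real$ such that $t_\xi=\xi$ on $D_\xi$ and $t_\xi-\xi_0$ is $\eta_0$-Lipschitz. Define
\begin{equation}\label{clamp}
\sigma_\xi=\max\{\xi-\delta/2,\ \min\{t_\xi,\ \xi+\delta/2\}\}.
\end{equation}
This function is $(1+\eta_0)$-Lipschitz, and $|\sigma_\xi-\xi|\le\delta/2$.

Fix $b\in D$ and put $U_b=B(b,\delta/6)$ and $L_b=\{\xi\in L:b\notin D_\xi\}$. If $\xi\in L\setminus L_b$, then $t_\xi-\xi$ is $3$-Lipschitz and vanishes at $b$, so $\sigma_\xi=t_\xi$ on $U_b$. The set $L_b$ is compact because $F_b$ is finite-dimensional. It misses $Z$ because $\|\xi-\xi_0\|\le\varepsilon$ on $L\cap Z$. Thus $L_b$ is good.

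For $\xi\in L_b$, replace the functions $\xi\pm\delta/2$ in \eqref{clamp} by $s_\xi\pm\delta/2$, where $(s_\xi)_{\xi\in L_b}$ is $\eta'$-tame and approximates the functionals as closely as we wish. For $\xi\in L\setminus L_b$, keep $t_\xi$. Adding $\xi_0$ to the finite sets $E$, we see that the resulting family is $\eta'$-tame. So on $U_b$ the family $(\sigma_\xi)_{\xi\in L}$ can be approximated by $\eta'$-tame families with any prescribed accuracy, uniformly in $\xi$.

Take a partition of unity for $\{U_b\}$ from Lemma \ref{pu}, and let $\tau=\frac12\min\{\delta,\eta-\eta'\}$. For each index $i$ choose an $\eta'$-tame family $(g_{i,\xi})_{\xi\in L}$ on $U_i$ with $|g_{i,\xi}-\sigma_\xi|\le\tau_i$. By Lemma \ref{glue}, whose ball does not depend on $\xi$, the functions $\sum_i\psi_ig_{i,\xi}$ form an $\eta$-tame family. Each is within $\delta$ of the corresponding $\xi$. Hence $L$ is good.
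\end{proof}

\begin{prop}\label{affine}
Let $X$ be an Asplund space with (FN), let $f:X\to\Real$ be $1$-Lipschitz, and let $\eta,\delta>0$. There is $h:X\to\Real$ with $|h-f|\le\delta$ such that each point has a neighborhood on which $h-\xi$ is $\eta$-Lipschitz for some $\xi\in B_{X^*}$.
\end{prop}

\begin{proof}
It suffices to obtain this with $2\delta$ and $7\eta$. Take $(s_\xi)$ from Proposition \ref{tame} and put
\[
h_0(x)=\inf_{a\in X}\ \sup_{\xi\in B_{X^*}}\{f(a)+s_\xi(x)-\xi(a)\}.
\]
With $\xi$ in place of $s_\xi$ this formula gives $f$, so $|h_0-f|\le\delta$. By tameness, each point has a neighborhood on which $h_0$ agrees with a $p$-Lipschitz function $u:X\to\Real$, where $p=p_E+\eta\|\cdot\|$ and $E\subset B_{X^*}$ is finite. We show that such a $u$ is a uniform limit of functions having the required local property with $6\eta$. Lemma \ref{glue}, with $\tau\le\min\{\delta,\eta/2\}$, then finishes the proof.

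Let $Y=\bigcap_{\zeta\in E}\ker\zeta$. Choose finitely many points of $B_{X/Y}$ whose convex hull contains $\frac23B_{X/Y}$, lift them to vectors of norm at most $\frac43$, and let $V$ be the span of the lifts. Every $z\in X$ can then be written as
\[
z=v+y,\qquad v\in V,\quad y\in Y,\quad\|v\|\le2\|z\|,\quad\|y\|\le3\|z\|.
\]
Let $\tilde u$ be the convolution of $u$ along $V$ with a smooth probability density of small support. Then $\tilde u$ is $p$-Lipschitz and uniformly close to $u$, and its partial derivative $d_V\tilde u:X\to V^*$ is continuous.

Fix $x_0$ and let $\ell=d_V\tilde u(x_0)$. Since $\ell\le p$ on $V$, the Hahn-Banach theorem gives $\ell=(\xi+\eta\zeta)|_V$ with $\xi\in\operatorname{conv}E$ and $\zeta\in B_{X^*}$. For $x$ and $x+z$ near $x_0$, decompose $z$ as above. As $\xi(y)=0$,
\begin{align*}
\tilde u(x+z)-\tilde u(x)-\xi(z)={}&[\tilde u(x+v+y)-\tilde u(x+v)]\\
&+[\tilde u(x+v)-\tilde u(x)-\ell(v)]+\eta\zeta(v).
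\end{align*}
The first term is bounded by $\eta\|y\|\le3\eta\|z\|$ and the third by $2\eta\|z\|$. By continuity of $d_V\tilde u$, the second is bounded by $\eta\|z\|$ on a small enough neighborhood.
\end{proof}

\begin{lem}\label{pri}
Let $X$ have a Lipschitz $C^k$-smooth bump and projections as in (C). If $P_\alpha X$ has $(*^k)$ with constant $2$ for every $\alpha<\mu$, then $X$ has $(*^k)$.
\end{lem}

\begin{proof}
Let $f$ be $1$-Lipschitz. By rescaling, it suffices to find $g\in C^k(X)$ with $\sup|g-f|$ and $\Lip(g)$ bounded independently of $f$. We may assume that $\mu$ is a limit ordinal, as it is in the Amir-Lindenstrauss construction.

The bump provides $R>1$ and a Lipschitz $C^k$-smooth $\beta:X\to[0,1]$ with $\beta(z)=0$ for $\|z\|\le1$ and $\beta(z)=1$ for $\|z\|\ge R$. Put $N(z)=R\sum_{j\ge0}2^j\beta(2^{-j}z)$. This sum is locally finite, and at each point at most $1+\log_2R$ terms have non-zero derivative. So $N$ is $C^k$-smooth and Lipschitz. Also $N(0)=0$ and $N(z)\ge\|z\|-R$. With $\Lambda=1+\Lip(N)$, the functions $v_\alpha(x)=f(P_\alpha x)-N(x-P_\alpha x)$ satisfy
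\[
f(x)-\Lambda\|x-P_\alpha x\|\le v_\alpha(x)\le f(x)+R.
\]
Let $H=\Lambda R+1$, $w_*=v_0+H$, $w_\mu=f$, and
\[
w_\alpha(x)=\max\{v_\alpha(x),v_{\alpha+1}(x)\}+H\beta(x-P_\alpha x)\qquad(\alpha<\mu).
\]
The function $\Phi=\max\{w_*,\sup_\alpha w_\alpha\}$ is Lipschitz, and $\Phi\le f+R+H$.

We have $\Phi>f$. Indeed, if $\|x\|<R$, then $w_*(x)>f(x)$. Otherwise there is a last $\alpha$ with $\|x-P_\alpha x\|\ge R$, and then $w_\alpha(x)\ge v_{\alpha+1}(x)+H>f(x)$.

Next we claim that, for each $x$,
\begin{equation}\label{jump}
\Phi(x)=w_*(x),\quad\text{or}\quad\Phi(x)=w_\alpha(x)\text{ for some $\alpha<\mu$ with }P_{\alpha+1}x\ne P_\alpha x.
\end{equation}
Suppose that $\Phi(x)>w_*(x)$. The map $\alpha\mapsto w_\alpha(x)$ is upper semicontinuous on the compact interval $[0,\mu]$, so it has a largest maximizer $\alpha$. Since $\Phi>f$, we have $\alpha<\mu$. If $P_{\alpha+1}x=P_\alpha x$, then $w_{\alpha+1}(x)\ge w_\alpha(x)$, which is impossible. This proves \eqref{jump}.

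Apply the hypothesis to the restrictions of $f$ to the spaces $P_\alpha X$, and smooth the maximum of two real numbers. For $\alpha<\mu$ and $n\ge1$ this gives $C^k$-smooth functions $w_{\alpha,n}$ with $w_\alpha-2^{-n}\le w_{\alpha,n}\le w_\alpha$, whose Lipschitz constants are bounded independently of $\alpha$, $n$ and $f$. The functions
\[
t_*=w_*+2,\qquad t_{\alpha,n}(x)=w_{\alpha,n}(x)+3\cdot2^{-n}\beta\big(2^n(P_{\alpha+1}-P_\alpha)x\big)
\]
are also $C^k$-smooth with such a bound.

We apply Lemma \ref{sup} with $a=2$, $a_*=1$ and $a_{\alpha,n}=2^{-n}$. Condition (i) is clear, and (ii) follows from \eqref{jump} on taking $n$ large. If $t_{\alpha,n}(x)>\Phi(x)+\varepsilon$, then $3\cdot2^{-n}>\varepsilon$ and $\|(P_{\alpha+1}-P_\alpha)x\|>2^{-n}$. By continuity of $\alpha\mapsto P_\alpha x$, the map $x\mapsto(\|(P_{\alpha+1}-P_\alpha)x\|)_\alpha$ takes values in $c_0([0,\mu))$. It is $2$-Lipschitz, so (iii) follows. The resulting $g$ is $C^k$-smooth, obeys the same Lipschitz bound, and satisfies $|g-f|\le R+H+2$.
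\end{proof}

\begin{lem}\label{transfer}
Let $X$ be any Banach space having $(*^k)$ with constant $C_0$ for every equivalent norm. Then the assertion of Theorem \ref{main} on manifolds holds with $\Lip(g)\le C_0K^2\Lip(f)+r$.
\end{lem}

\begin{proof}
Cover $M$ by domains $U$ of charts $\varphi$ satisfying \eqref{wu}, with $\varphi(U)$ convex and $\inf_U\varepsilon>0$. If $u$ is $1$-Lipschitz on $M$, integration along segments shows that $u\circ\varphi^{-1}$ is $K$-Lipschitz for $|||\cdot|||$. Extend it to $X$, approximate it, and compose with $\varphi$. By \eqref{wu}, $u$ is on $U$ a uniform limit of $C^k$-smooth functions with derivatives bounded by $C_0K^2$.

Lemma \ref{pu} therefore gives a $C^k$-smooth partition $(\psi_i)$. Take $\tau=r$ in \eqref{tau}, and choose $g_i\in C^k(U_i)$ with $|g_i-f|<\min\{\tau_i,\inf_{U_i}\varepsilon\}$ and $\|dg_i\|\le C_0K^2\Lip(f)$. Then $g=\sum_i\psi_ig_i$ satisfies $|g-f|<\varepsilon$ and
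\[
dg=\sum_i\psi_i\,dg_i+\sum_i(g_i-f)\,d\psi_i .
\]
The bound follows from \eqref{mv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{transfer} it suffices to prove the assertion on $X$. Fix an equivalent norm, a $1$-Lipschitz function $f$ and $\eta,\delta>0$. In all three cases $X$ is Asplund and has (FN), by (A) and Lemma \ref{fn}.

(a) For this norm $X$ has $(*^k)$ with some constant $C$. Take $h$ from Proposition \ref{affine}. On a ball where $h-\xi$ is $\eta$-Lipschitz, apply $(*^k)$ to an extension of $h-\xi$. It follows that $h$ is, on that ball, a uniform limit of $(1+C\eta)$-Lipschitz $C^k$-smooth functions. Lemma \ref{glue}, with a $C^k$-smooth partition and $\tau\le\min\{\delta,\eta\}$, gives $g\in C^k(X)$ with $|g-f|\le2\delta$ and $\Lip(g)\le1+(C+2)\eta$.

(b) Let $\eta_n=2^{-n}\eta$. Proposition \ref{affine} gives $h_0$ with $|h_0-f|\le\delta$, $\Lip(h_0)\le1+\eta$ and $\osc(h_0,\cdot)<\eta_0$. Suppose that $h_n$ is Lipschitz and $\osc(h_n,\cdot)<\eta_n$. Cover $X$ by balls on which $h_n=\xi+u$, with $\xi\in X^*$ and $u$ an $\eta_n$-Lipschitz function on $X$. By Proposition \ref{affine}, $u$ is a uniform limit of functions $\tilde u$ with $\osc(\tilde u,\cdot)\le\eta_n/4$ and $\Lip(\tilde u)\le5\eta_n/4$. Patch the functions $\xi+\tilde u$ by Lemma \ref{glue}, with $\tau<\min\{\eta_n/8,2^{-n}\delta\}$. The partition need not be smooth. We obtain $h_{n+1}$ with
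\[
\osc(h_{n+1},\cdot)<\eta_{n+1},\qquad\Lip(h_{n+1}-h_n)\le3\eta_n,\qquad|h_{n+1}-h_n|\le2^{-n}\delta.
\]
The limit $g$ satisfies $|g-f|\le3\delta$ and $\Lip(g)\le1+7\eta$. It is $C^1$-smooth, since $\osc(g,\cdot)\le\eta_n+\Lip(g-h_n)\to0$.

(c) We use induction on $\dens X$. If $X$ is separable, it has $(*^k)$ by (D). Otherwise each $P_\alpha X$, $\alpha<\mu$, is a WCG space of smaller density with a Lipschitz $C^k$-smooth bump. By the inductive hypothesis it has $(*^k)$ with constant $2$, so $X$ has $(*^k)$ by Lemma \ref{pri}. In both cases (a) brings the constant down to any number greater than $1$.
\end{proof}

\section{Corollaries}

Hilbert spaces are WCG and have Lipschitz $C^\infty$-smooth bumps. Letting $K$ decrease to $1$ in Theorem \ref{main}, we get the answer to the opening question.

\begin{cor}
Let $M$ be a Riemannian manifold, separable or not. For every Lipschitz $f:M\to\Real$, every continuous $\varepsilon:M\to(0,\infty)$ and every $r>0$ there is $g\in C^\infty(M)$ with $|g-f|<\varepsilon$ and $\Lip(g)\le\Lip(f)+r$. The same holds, with $g\in C^k(M)$, on every $C^k$ Finsler manifold in the sense of Palais whose model is as in Theorem \ref{main}.
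\end{cor}

A manifold $M$ is \emph{$C^k$-uniformly bumpable} if there are $R,\delta_0>0$ with the following property. For each $p\in M$ and $0<\delta<\delta_0$, some $C^k$-smooth $b:M\to[0,1]$ has $b(p)=1$, vanishes where $d_M(p,\cdot)\ge\delta$, and satisfies $\Lip(b)\le R/\delta$. The next result is a non-separable counterpart of \cite[Theorem 5.2]{JS}.

\begin{cor}
For a $K$-weak-uniform $C^k$ Finsler manifold $M$ modeled on a WCG space $X$, the following are equivalent:
\begin{enumerate}
\item $X$ has a Lipschitz $C^k$-smooth bump;
\item Lipschitz functions on $M$ can be approximated as in Theorem \ref{main};
\item $M$ is $C^k$-uniformly bumpable.
\end{enumerate}
In particular, all Riemannian manifolds are $C^\infty$-uniformly bumpable.
\end{cor}

\begin{proof}
Theorem \ref{main} gives (1)$\Rightarrow$(2). For (2)$\Rightarrow$(3), approximate $d_M(p,\cdot)$ within $\delta/4$, and compose with a smooth $(3/\delta)$-Lipschitz function which falls from $1$ to $0$ on $[\delta/4,3\delta/4]$. For (3)$\Rightarrow$(1), take $\delta$ small, carry $b$ to $X$ by a chart satisfying \eqref{wu}, and extend it by zero.
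\end{proof}

\section{Optimality of the Constant}

Each of the two inequalities in \eqref{wu} costs a factor $K$ in Lemma \ref{transfer}. Both losses can occur along one nowhere differentiable Lipschitz curve in $c_0$.

\begin{thm}
Let $K>1$ and $C<K^2$. There are a $K$-weak-uniform $C^\infty$ Finsler manifold $M$ modeled on $c_0$ and a $1$-Lipschitz function on $M$ which is not a uniform limit of $C$-Lipschitz $C^1$-smooth functions.
\end{thm}

\begin{proof}
Let $M=X$ be the real space of null sequences $x=(x_j)_{j\ge0}$, with $x_0\in\Real$ and $x_j\in\mathbb C$ for $j\ge1$, under the supremum norm. It is isomorphic to $c_0$. Fix $0<\eta<1/2$.

\emph{Step 1. The Finsler structure.} Let $s_j=e^{-2j/\eta}$. Let $(\chi_j)_{j\ge0}$ be the partition of unity on $(0,\infty)$ which is piecewise linear in $\log s$ with nodes $s_j$, with $\chi_j(s_j)=1$ and $\chi_0=1$ on $[1,\infty)$. Put $\chi_j(0)=0$. Then $\sum_j|\chi_j'(s)|\le\eta/s$. For $j\ge1$ let $\lambda_j=2s_{j-1}/\eta$, so that $\supp\chi_j\subset(0,\eta\lambda_j)$. Define
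\[
T(t)=(t,\lambda_1e^{it/\lambda_1},\lambda_2e^{it/\lambda_2},\dots),\qquad w(t)=(1,ie^{it/\lambda_1},ie^{it/\lambda_2},\dots).
\]
The curve $T:\Real\to X$ is $1$-Lipschitz, and its coordinatewise derivative $w(t)$ is never in $X$. The function $\rho(x)=\|x-T(x_0)\|$ is $2$-Lipschitz and vanishes exactly on $\Sigma=T(\Real)$. Put
\[
|v|_x=\max\Big\{\|v\|,\ K\sum_{j\ge0}\chi_j(\rho(x))|v_j|\Big\}.
\]

Let $(t_j)_{j\ge1}$ be dense in $[0,1]$. Let $w^j\in X$ be $w(t_j)$ truncated after the $j$-th coordinate, and let $\zeta_j(v)=\operatorname{Re}(v_j\overline{w(t_j)_j})$. Then $\|w^j\|=\|\zeta_j\|=\zeta_j(w^j)=1$. The operator
\[
Q_jv=v-(1-K^{-1})\zeta_j(v)w^j
\]
has norm at most $2-K^{-1}\le K$. Its inverse $v\mapsto v+(K-1)\zeta_j(v)w^j$ also has norm at most $K$. Moreover $\|Q_jw^j\|=1/K$, and $Q_jv\to v$ for each $v$.

Let $c_j=T(t_j)+2^{-j}e_1$, $r_j=2^{-j}\eta/10$ and $B_j=B(c_j,r_j)$. As $\rho(c_j)=2^{-j}$, these balls have disjoint closures, which miss $\Sigma$ and form a locally finite family in $X\setminus\Sigma$. With $\theta_j(x)=1-\|x-c_j\|/r_j$, define
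\[
\|v\|_x=(1-\theta_j(x))|v|_x+\theta_j(x)\|Q_jv\|\quad(x\in B_j),\qquad\|v\|_x=|v|_x\quad\text{elsewhere}.
\]
All these norms lie between $K^{-1}\|\cdot\|$ and $K\|\cdot\|$, and they equal $\|\cdot\|$ on $\Sigma$. Off $\Sigma$ they depend continuously on $x$, uniformly for $\|v\|\le1$. As $\rho(x)\to0$, we have $\|v\|_x\to\|v\|$ for each $v$. So the structure is continuous on $TM$ and $K$-weak-uniform.

\emph{Step 2. With $A=\frac1{K(1-\eta)}+4\eta$, we have $d_M(T(0),T(1))\ge(1-\eta)/A$.} Let $f_0(x)=x_0$. For $j\ge1$, on $\{\rho<\eta\lambda_j\}$, let
\[
f_j(x)=x_0+\lambda_j\operatorname{Arg}(x_je^{-ix_0/\lambda_j}).
\]
Then $|f_j-f_0|\le2\rho$ and $|df_j(x)v|=\lambda_j|\operatorname{Im}(v_j/x_j)|\le|v_j|/(1-\eta)$. Put $f=f_0+\sum_j\chi_j(\rho)(f_j-f_0)$. If $\gamma$ is a piecewise $C^1$ path, then at almost every time with $\gamma\notin\Sigma$,
\begin{equation}\label{speed}
|(f\circ\gamma)'|\le\frac1{1-\eta}\sum_j\chi_j(\rho(\gamma))|\gamma_j'|+4\eta\|\gamma'\|\le A|\gamma'|_\gamma.
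\end{equation}
The first inequality, together with $|f-f_0|\le2\rho$, shows that $f$ is $5$-Lipschitz for $\|\cdot\|$.

At a non-isolated point of $\gamma^{-1}(\Sigma)$ where $\gamma$ is differentiable, $\gamma'=\gamma_0'\,w(\gamma_0)$ coordinatewise. Since $\gamma'\in X$, this forces $\gamma'=0$. Hence \eqref{speed} holds almost everywhere.

If $\gamma$ joins $T(0)$ to $T(1)$, the range of $f\circ\gamma$ contains $[0,1]$. The set $f(\bigcup_jB_j)$ has measure at most $\sum_j10r_j=\eta$. By \eqref{speed}, the values taken while $\gamma$ is outside the balls have measure at most $A$ times the length of $\gamma$. This proves Step 2.

\emph{Step 3. If $g\in C^1(M)$ is Lipschitz, then $|g(T(1))-g(T(0))|\le\Lip(g)/K$.} Elements of $X^*$ are summable sequences, so they act on bounded sequences. By dominated convergence, $(g\circ T)'(t)=\langle dg(T(t)),w(t)\rangle$ for every $t$. Given $t\in[0,1]$, pass to a subsequence with $t_j\to t$. Then $dg(c_j)\to dg(T(t))$ in norm, and $w^j\to w(t)$ boundedly and coordinatewise. By \eqref{mv},
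\[
|(g\circ T)'(t)|=\lim_j|dg(c_j)w^j|\le\Lip(g)\lim_j\|w^j\|_{c_j}=\Lip(g)/K.
\]

Finally, if $g\in C^1(M)$ is within $\eta$ of $d_M(T(0),\cdot)$, Steps 2 and 3 give $\Lip(g)\ge K((1-\eta)/A-2\eta)$. This tends to $K^2$ as $\eta\to0$.
\end{proof}

\section{Arbitrary Asplund Spaces}

By (A), property $(*^1)$ can only hold in Asplund spaces, and it implies the existence of a $C^1$-smooth bump. Whether every Asplund space has such a bump is an old problem; see \cite{Hay,HH}.\footnote{A consistent counterexample is mentioned in \cite{Sm}, where it is quoted from another source. That assertion is incompatible with Theorem \ref{asplund}. We have not seen a proof of it, and to our knowledge the later literature treats the problem as open.} For support functions we can dispense with (FN), and this is enough to answer it.

\begin{thm}\label{asplund}
Let $X$ be an Asplund space and $U=B(0,1)$. For every non-empty weak$^*$ compact $L\subset B_{X^*}$ and every $0<\delta\le1$ there is a $(1+\delta)$-Lipschitz $g\in C^1(U)$ with $|g-p_L|\le\delta$. In particular, $X$ has a Lipschitz $C^1$-smooth bump.
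\end{thm}

\begin{proof}
We construct the approximations for all pairs $(L,\delta)$ at once, as a fixed point. Let $\mathcal G$ be the set of families $g=(g_{L,\delta})$ of functions on $U$ such that $|g_{L,\delta}-p_L|\le\delta$ and $g_{L,\delta}$ is $(p_L+\delta\|\cdot\|)$-Lipschitz. It contains the family $(p_L)$, and it is complete for the metric
\[
d(g,\tilde g)=\sup_{L,\delta}\ \delta^{-1}\sup_U|g_{L,\delta}-\tilde g_{L,\delta}|.
\]

\emph{Step 1. A map $\mathcal T:\mathcal G\to\mathcal G$.} For each pair $(L,\delta)$ use (A) to fix a decreasing transfinite sequence of weak$^*$ compact sets as follows. Let $L_0=L$. Obtain $L_{\alpha+1}$ by removing from $L_\alpha$ a non-empty relatively open set of diameter at most $\delta$, and take intersections at limit ordinals. By compactness there is $\mu$ with $L_\mu\ne\emptyset=L_{\mu+1}$. For $\alpha\le\mu$, the weak$^*$ closure $S_\alpha$ of $L_\alpha\setminus L_{\alpha+1}$ has diameter at most $\delta$.

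Let $\theta:\Real\to[0,1]$ be smooth, with $\theta=0$ on $(-\infty,1]$, $\theta=1$ on $[2,\infty)$ and $|\theta'|\le2$. Put $\delta_n=2^{-n}\delta/100$ for $n\ge1$. Given $g\in\mathcal G$, define
\begin{align*}
t_{\alpha,n}&=g_{S_\alpha,\delta_n}-\delta_n+4\delta_n\,\theta\big(2^n(g_{S_\alpha,\delta_n}-g_{L_{\alpha+1},\delta_n})\big)\qquad(\alpha<\mu),\\
t_{\mu,n}&=g_{S_\mu,\delta_n}+3\delta_n.
\end{align*}
We check the hypotheses of Lemma \ref{sup} with $\Phi=p_L$, $a=\delta$ and $a_{\alpha,n}=\delta_n$.

(i) We have $t_{\alpha,n}\le p_L+4\delta_n$.

(ii) Fix $x\in U$. By compactness there is a last $\alpha$ such that $L_\alpha$ meets $\{\xi\in L:\xi(x)=p_L(x)\}$. Then $p_{S_\alpha}(x)=p_L(x)$, and either $\alpha=\mu$ or $p_{L_{\alpha+1}}(x)<p_L(x)$. In both cases $t_{\alpha,n}(x)\ge p_L(x)+2\delta_n$ for large $n$.

(iii) If $t_{\alpha,n}(x)>p_L(x)+\varepsilon$, then $4\delta_n>\varepsilon$, which leaves finitely many $n$. If also $\alpha<\mu$, the value of $\theta$ must be positive, and therefore
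\[
p_{L_\alpha}(x)-p_{L_{\alpha+1}}(x)>2^{-n}-2\delta_n>2^{-n-1}.
\]
The functions $p_{L_\alpha}-p_{L_{\alpha+1}}$ are non-negative and $2$-Lipschitz, and their sum is at most $2$ on $U$. So locally only finitely many $\alpha$ occur.

Let $(\mathcal Tg)_{L,\delta}$ be the function given by Lemma \ref{sup}. It is within $\delta$ of $p_L$. Note that
\begin{equation}\label{small}
\text{the function }s\mapsto4\delta_n\theta(2^ns)\text{ has derivative at most $\delta/10$ in modulus.}
\end{equation}
All members of the family $g$ are $2$-Lipschitz, so each $t_{\alpha,n}$ is $(p_L+(\delta_n+\frac25\delta)\|\cdot\|)$-Lipschitz. Hence $\mathcal Tg\in\mathcal G$. By \eqref{small} and the last claim of Lemma \ref{sup},
\[
|(\mathcal Tg)_{L,\delta}-(\mathcal T\tilde g)_{L,\delta}|\le(1+\delta/5)\,\delta_1\,d(g,\tilde g)\le\frac{\delta}{100}\,d(g,\tilde g).
\]
Thus $\mathcal T$ is a contraction. Let $g$ be its fixed point.

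\emph{Step 2. The fixed point is smooth.} Let
\[
\Omega(\delta)=\sup\{\osc(g_{L,\delta'},x):\ L,\ \delta'\le\delta,\ x\in U\}\le2.
\]
For $\xi\in S_\alpha$ the function $g_{S_\alpha,\delta_n}-\xi$ is $(\delta+\delta_n)$-Lipschitz. Also $\delta_n\le\delta/200$. Now use $g=\mathcal Tg$, the local form given by Lemma \ref{sup}, \eqref{chain} and \eqref{small}. They yield
\[
\osc(g_{L,\delta},x)\le\sup_{\alpha,n}\osc(t_{\alpha,n},x)\le\min\{2\delta,\ \Omega(\delta/200)\}+\frac\delta5\,\Omega(\delta/200).
\]
Consequently $\Omega(\delta)\le3\delta$ and $\Omega(\delta)\le2\,\Omega(\delta/200)$. Iterating, $\Omega(\delta)\le3\delta\cdot100^{-m}$ for every $m$. So $\Omega=0$, and each $g_{L,\delta}$ is $C^1$-smooth.

For the bump, take $L=B_{X^*}$ and $\delta=1/8$. Compose $g_{L,\delta}$ with a smooth function equal to $1$ up to $1/4$ and to $0$ from $1/2$ on, and extend by zero.
\end{proof}

\begin{cor}
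Every Asplund space admits $C^1$-smooth partitions of unity.
\end{cor}

\begin{proof}
By Toru\'nczyk's criterion \cite[Section VIII.3]{DGZ}, it suffices to find a $\sigma$-locally finite base consisting of sets $\{g\ne0\}$ with $g\in C^1(X)$. Call such sets smooth.

Let $(x_\alpha)$ be a well-ordered dense family in $X$. For a finite, possibly empty, sequence $s=(\alpha_1,\dots,\alpha_m)$, put $F_s=\spn\{x_{\alpha_1},\dots,x_{\alpha_m}\}$. Consider the seminorms $d_{s,\alpha}=\dist(\cdot,F_s+\spn\{x_\beta\}_{\beta<\alpha})$ and their jumps $J_{s,\alpha}=d_{s,\alpha}-d_{s,\alpha+1}$. Let
\[
W(s,n)=\{x\in B(0,n):\ J_{(\alpha_1,\dots,\alpha_{i-1}),\alpha_i}(x)>1/n\text{ for }1\le i\le m\}.
\]
The jumps are non-negative and $2$-Lipschitz, and $\sum_\alpha J_{s,\alpha}(x)\le\|x\|$. So, for fixed $m$ and $n$, the sets $W(s,n)$ form a locally finite family.

Let $x\in X$ and $\varepsilon>0$, and start with $s$ empty. As long as $\dist(x,F_s)\ge\varepsilon$, the first index at which $d_{s,\cdot}(x)<\varepsilon$ is a successor $\alpha+1$, and we append $\alpha$ to $s$. The corresponding jump is positive. The appended ordinals strictly decrease, so the process stops. We obtain $s$ with $\dist(x,F_s)<\varepsilon$ and $x\in W(s,n)$ for large $n$.

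By Theorem \ref{asplund}, continuous seminorms are uniform limits of $C^1$-smooth functions on each ball. Hence there are smooth sets $W'(s,n)$ between $W(s,n)$ and $W(s,2n)$, and smooth sets $B'(y,r)$ between $B(y,r)$ and $B(y,2r)$. Let $(y_{s,l})_{l\ge1}$ be dense in $F_s$. The sets $W'(s,n)\cap B'(y_{s,l},1/q)$ form a base, and they are locally finite for fixed $m,n,l,q$.
\end{proof}

\end{document}
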